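\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

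\title{Birational Anabelian Geometry of Curves in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the birational anabelian conjecture for curves over every field of characteristic $p>0$ whose absolute Galois group is not a pro-$p$ group. Over all other fields of characteristic $p$ the assertion is false. In particular, we prove the conjecture over the local fields $\F_q((s))$.
\end{abstract}

\maketitle

\section*{Introduction}

Birational anabelian geometry asks to what extent a function field is determined by its absolute Galois group. Let $F$ be a function field of one variable with field of constants $k$. Then there is an exact sequence
\[1\to\Pi_F\to G_F\to G_k\to 1,\]
in which $G_F=\Aut(\bar F/F)$ and $\Pi_F$ is the absolute Galois group of $F\bar k$. Grothendieck conjectured that for finitely generated $k$, isomorphisms between such sequences come from isomorphisms of fields (\cite{Gro}). Since this was proven, the problem has been to find the base fields $k$ over which it remains true. In this paper we solve that problem in positive characteristic. There the Galois group depends only on the perfect closure $F^{\pf}$, and it commutes with the Frobenius automorphism. With these two provisos, the answer is as follows (see Theorem~\ref{main}):

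\begin{introthm}\label{thmA}
Let $F/k$ and $F'/k'$ be function fields of one variable of characteristic $p>0$, and suppose that $G_k$ is not a pro-$p$ group. Then every isomorphism $G_F\to G_{F'}$ that maps $\Pi_F$ onto $\Pi_{F'}$ is induced by an isomorphism $\bar F\to\bar F'$ that maps $F^{\pf}$ onto $F'^{\pf}$ and $k^{\pf}$ onto $k'^{\pf}$. This isomorphism is unique up to a power of Frobenius.
\end{introthm}

The theorem applies, for example, to all Hilbertian fields, all pseudofinite fields and all discretely valued fields of characteristic $p$. For $k=\F_q((s))$ it gives a bijection between isomorphisms of perfect closures over $k^{\pf}$ and outer isomorphisms of Galois groups over $G_k$ (Corollary~\ref{local}). This is the equal characteristic counterpart of the birational Isom-theorem that Mochizuki proved for curves over $p$-adic fields.

The hypothesis on $k$ cannot be weakened. If $k$ is algebraically closed, then $G_F$ is a free profinite group, by theorems of Harbater and Pop (\cite{Har}, \cite{Pop95}). The same is true whenever $G_k$ is a pro-$p$ group, because $k$ is then a large field and $G_F$ is projective. For each such $k$ and each $F/k$, the conclusion of Theorem~\ref{thmA} fails (Theorem~\ref{main}(b)). Over an algebraically closed field, however, the only information that is lost is the position of the inertia groups (see Theorem~\ref{geometric}):

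\begin{introthm}\label{thmB}
Let $E$ and $E'$ be function fields of one variable over algebraically closed fields of characteristic $p>0$. Then every isomorphism $G_E\to G_{E'}$ that induces a bijection between the inertia groups of points is induced by an isomorphism $\bar E\to\bar E'$ that maps $E$ onto $E'$.
\end{introthm}

Theorem~\ref{thmA} was known for finite $k$ by Uchida (\cite{Uch}) and for finitely generated $k$ by Pop (\cite{Pop94}, \cite{Pop00}). In those two cases no condition on the geometric subgroups is needed; we do not remove that condition in general. In characteristic zero, Mochizuki treated subfields of finitely generated extensions of $\Q_p$ (\cite{Moc99}). A larger class, the Kummer-faithful fields, is studied in \cite{Moc15} and \cite{Hos}. That method recovers functions and their values from Kummer classes, and so it needs $k^\times$ and the groups of rational points of Jacobians to have no non-trivial divisible elements. It does not apply to $\F_q((s))$, where every principal unit is an $n$-th power for all $n$ prime to $p$. In transcendence degree at least two the arithmetic of the constants is not needed at all: see \cite{BT} and \cite{Pop12} for the constant field $\bar\F_p$, and \cite{OAI} for a theorem announced over all algebraically closed fields. For curves over algebraically closed fields, L\"udtke reconstructed $E$ from the much larger group of all automorphisms of $\bar E$ over the constants, together with its subgroup $G_E$ (\cite{Lud}).

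The work closest to ours is that of Tamagawa (\cite{Tam99}, \cite{Tam03}). He showed that the fundamental group of a punctured line in characteristic $p$ detects the $\F_p$-linear relations among the punctures, which essentially gives the case of genus zero of Theorem~\ref{thmB}. We know of no reference for higher genus. We follow Raynaud (\cite{Ray}) and Tamagawa in studying Hasse--Witt invariants of cyclic covers by means of a theta divisor. Our new observation concerns the covers whose local monodromy exponents have only the digits $0$ and $p-1$ in base $p$. Whether such a cover is ordinary in a given eigenspace depends only on linear equivalence classes of sums of branch points, and conversely this dependence detects linear equivalence. The passage from there to the field uses the fundamental theorem of projective geometry, as in \cite{BT}. To deduce Theorem~\ref{thmA}, we locate valuations by a theorem of Engler, Nogueira and Koenigsmann. If $k$ is henselian, that theorem does not distinguish the points of the curve from many other valuations, and we separate them by means of the product formula.

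The paper has four sections. Section~\ref{valuations} contains the valuation theory, including the characterization of points by the product formula (Proposition~\ref{points}). In Section~\ref{HW} we prove the criterion for ordinarity (Proposition~\ref{criterion}). Theorem~\ref{thmB} is proven in Section~\ref{reconstruction}, and Theorem~\ref{thmA} in Section~\ref{conjecture}.

\section{Valuations on function fields}\label{valuations}

In this section we show that the points of a curve can be recognized within a larger class of valuations. Throughout the paper, all fields have characteristic $p>0$, and $\ell$ is a prime different from $p$. Subgroups of profinite groups are closed and homomorphisms are continuous. By the Artin--Schreier theorem, all of our absolute Galois groups are torsion-free.

Valuations may have any rank. We say that $w$ \emph{refines} $w'$ if their valuation rings satisfy $O_w\subseteq O_{w'}$. For a valuation $w$ on $\bar K$, we write $I_w\subseteq D_w\subseteq G_K$ for the inertia and decomposition groups. We use the following three facts.

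\begin{enumerate}[(V1)]
\item If $w$ has rank one, $w'$ is non-trivial and $D_w\cap D_{w'}\neq1$, then $w'$ refines $w$ and $D_{w'}\subseteq D_w$. This follows from F.~K.~Schmidt's theorem (\cite[Section~4.4]{EP}).
\item Every field $K$ has a \emph{canonical henselian valuation} $c_K$. It is invariant under $\Aut(K)$ and comparable with every henselian valuation on $K$. It is non-trivial if $K$ has a non-trivial henselian valuation and is not separably closed. If there are henselian valuations on $K$ with separably closed residue field, then $c_K$ is the coarsest one. Each of the other henselian valuations is comparable with all henselian valuations (\cite[Section~4.4]{EP}).
\item Let $S\subseteq G_K$ be a pro-$\ell$ subgroup that is not procyclic and has a non-trivial abelian normal subgroup. Then there is a valuation $w$ on $\bar K$ with $S\subseteq D_w$ and $S\cap I_w\ne1$. See \cite{EN}, \cite{EK} and \cite[Theorem~5.4.3]{EP}, applied to the fixed field of $S$.
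\end{enumerate}

\begin{lem}\label{comparable}
Let $k$ be a perfect field that is not algebraically closed, and let $\mathcal V$ be the set of valuations on $\bar k$ whose decomposition group is open in $G_k$. If $\mathcal V$ has a non-trivial element, then some non-trivial valuation $v$ on $\bar k$ is comparable with all elements of $\mathcal V$.
\end{lem}

\begin{proof}
Let $v$ be the extension of $c_k$. Any $u\in\mathcal V$ is henselian on some finite Galois extension $k_1$ of $k$. The extension $v_1$ of $c_{k_1}$ is invariant under $G_k$, and so it is henselian on $k$. If $u$ is non-trivial, then so is $v_1$, and hence so is $v$.

A henselian valuation on $k$ has separably closed residue field if and only if its extension to $k_1$ does, by torsion-freeness. If the residue field of $c_k$ is not separably closed, then $v$ is therefore comparable with $u$ by (V2). If it is separably closed, then (V2) shows that $v$ and $v_1$ refine each other. So $v=v_1$ is again comparable with $u$.
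\end{proof}

Now let $\Omega$ be an algebraically closed field, and let $X$ be a smooth connected projective curve over $\Omega$, with function field $E$, genus $g$ and Jacobian $J$. We identify the points $x\in X(\Omega)$ with the valuations $\ord_x$. By Abhyankar's inequality (\cite[Section~3.4]{EP}), a valuation $w$ on $E$ is of one of three kinds. It may be an immediate extension of $w|_\Omega$. It may be \emph{residue-transcendental}; then $w(E^\times)=w(\Omega^\times)$, and the residue field is a function field of one variable over that of $\Omega$. Or it may be \emph{value-transcendental}; then its residue field equals that of $\Omega$, and $w$ induces a surjection
\[\ord_w\colon E^\times\to w(E^\times)/w(\Omega^\times)\cong\Z,\]
defined up to sign. If $w$ refines a point $x$, then $\ord_w=\pm\ord_x$.

Fix a non-trivial valuation $v$ on $\Omega$, with valuation ring $O$ and maximal ideal $\mm$. Given $x\in X(\Omega)$, choose an affine neighborhood $U$ of $x$ and generators $z_1,\dots,z_r$ of its coordinate ring, such that $t:=z_1$ is a uniformizer at $x$ and the other $z_i$ vanish to order at least two. For $c\in\Omega^\times$ we define discs
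\begin{align*}
B(x,c)&=\{y\in U(\Omega)\mid v(z_i(y))>v(c)\text{ for all }i\},\\
\DD(x,c)&=\{\text{valuations $w$ on $E$ extending $v$}\mid w(z_i)>v(c)\text{ for all }i\}.
\end{align*}
The sets $B(x,c)$ are a neighborhood basis of $x$ in the $v$-adic topology. A valuation $w$ extending $v$ lies in $\DD(x,c)$ for all $c$ if and only if it refines $x$. We need the following form of Weierstrass preparation.

\begin{lem}\label{weierstrass}
If $v(c)$ is large enough, then $t$ maps $B(x,c)$ bijectively onto $c\mm$, and every $f\in E^\times$ can be written as
\[f=b\,u\prod_{y\in B(x,c)}\bigl(t-t(y)\bigr)^{\ord_y(f)},\]
where $b\in\Omega^\times$ and $w(u-1)>0$ for all $w\in\DD(x,c)$.
\end{lem}

\begin{proof}
For $i\geq2$ there is a relation $z_i=P_i(z)$, where $P_i$ has only terms of degree at least two. Put $T=z/c$. If $v(c)$ is large, then the polynomials $c^{-1}P_i(cT)$ have coefficients in $\mm$. Let $R$ be the localization of $O[T]/(T_i-c^{-1}P_i(cT)\mid i\geq2)$ at $(\mm,T)$. It is a localization of an \'etale $O[T_1]$-algebra. So it is a normal domain, and $R/\mm R$ is a discrete valuation ring with uniformizer $T_1$. Its localization at $(T)$ is $\OO_{X,x}$, so its fraction field is $E$. Every $w\in\DD(x,c)$ dominates $R$.

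For $a\in\mm$ we have $R/(T_1-a)=O$, since $O$ is henselian. The localization of $R$ at $(T_1-a)$ is then the local ring of a point $y\in B(x,c)$ with $t(y)=ca$. Conversely, each $y\in B(x,c)$ gives a local homomorphism $R\to O$, and so it arises in this way. This proves the first assertion, and it shows that $t-t(y)$ is a uniformizer at $y$.

For the second assertion we may assume that $f\in R$. If $h\in R\smallsetminus\mm R$, then $R/hR$ is flat over $O$ by \cite[11.3.7]{EGA}, and it is finite over $O$ by \cite[18.5.11]{EGA}. The ring $R_{\mm R}$ is an unramified extension of the Gauss valuation ring, so it is a valuation ring with value group $v(\Omega^\times)$. Hence $hf=bh'$ with $b\in O$ and $h,h'\in R\smallsetminus\mm R$. By flatness, $h$ divides $h'$. After dividing by $b$ we may thus assume that $f\notin\mm R$. If $f$ is not a unit, then the non-zero finite flat $O$-algebra $R/fR$ has an $O$-point. So $f$ is divisible by some $T_1-a$ with $a\in\mm$. By induction on the order of $f$ in $R/\mm R$, we find that $f$ is a unit times a product of such factors. Finally, a unit of $R$ is congruent to a constant modulo the maximal ideal.
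\end{proof}

Divisors modulo $\ell$ give a map $E^\times/E^{\times\ell}\to\bigoplus_{x\in X(\Omega)}\F_\ell$. Its kernel $J[\ell]$ is finite. Since $J(\Omega)$ is divisible, its image is the hyperplane on which the coordinates sum to zero. These two properties characterize the points.

\begin{prop}\label{points}
Let $(w_s)_{s\in\Sigma}$ be a family of value-transcendental valuations on $E$ whose restrictions to $\Omega$ are comparable with $v$, and write $\ord_s=\ord_{w_s}$. Suppose that these maps define a homomorphism
\[\delta\colon E^\times/E^{\times\ell}\to\bigoplus_{s\in\Sigma}\F_\ell\]
with finite kernel, whose image is a hyperplane $\sum_s\lambda_sn_s=0$ with all $\lambda_s\neq0$. Then every $w_s$ refines a point of $X$.
\end{prop}

\begin{proof}
If $w_s|_\Omega$ is coarser than $v$, we compose $w_s$ with the valuation induced by $v$ on its residue field. This changes neither $\ord_s$ nor the conclusion. So we may assume that each $w_s|_\Omega$ refines $v$. Let $\bar w_s$ be the coarsening of $w_s$ with valuation ring $O_{w_s}O$. It extends $v$, and $\ord_s(u)=0$ whenever $\bar w_s(u-1)>0$. For a disc $\DD$ we write $s\in\DD$ to mean $\bar w_s\in\DD$. If $v(c)$ is large, Lemma~\ref{weierstrass} gives
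\begin{equation}\label{ordformula}
\ord_s(f)=\sum_{y\in B(x,c)}\ord_y(f)\,\ord_s\bigl(t-t(y)\bigr)\qquad\text{for }s\in\DD(x,c).
\end{equation}

It suffices to show that every point $x$ is refined by some $w_{s(x)}$. For then the degree formula is a non-trivial linear relation on the image of $\delta$ that involves only the indices $s(x)$. It must be a multiple of the given relation, so these indices exhaust $\Sigma$.

Suppose that no $w_s$ refines $x$. Fix $s_2\in\Sigma$. Choose $c$ with $v(c)$ so large that \eqref{ordformula} holds and that $\DD:=\DD(x,c)$ contains neither $s_2$ nor any of the finitely many $s$ with $\ord_s(t)\not\equiv0\pmod\ell$. Choose distinct points $x_1,\dots,x_g\neq x$ whose sum is a non-special divisor. Choose discs $\DD_i=\DD(x_i,c_i)$ to which Lemma~\ref{weierstrass} applies, and shrink all of the discs so that each $B(x_i,c_i)$ is disjoint from $B:=B(x,c)$.

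The map $X^g\to J$ given by $(y_i)\mapsto\ell\sum(y_i-x_i)$ is \'etale at $(x_i)$. By the implicit function theorem for henselian fields (\cite[Section~7]{PZ}), for $y$ near $x$ there are points $y_i$, tending to $x_i$ as $y\to x$, such that
\[C_y:=y+\ell\sum y_i\quad\text{is linearly equivalent to}\quad C_x=x+\ell\sum x_i.\]
Let $h_y\in H^0(X,\OO(C_x))$ have divisor $C_y-C_x$. The linear system $|C_x|$ is a closed subvariety of a symmetric power of $X$. So we can scale $h_y$ in such a way that $h_y\to1$ in this finite dimensional vector space as $y\to x$.

Let $\mathcal K$ be the set of extensions of $v$ to $E$ that lie outside $\DD\cup\DD_1\cup\dots\cup\DD_g$, and let $\varphi\in H^0(X,\OO(C_x))$. No $w\in\mathcal K$ refines a pole of $\varphi$. Hence $\varphi\in O_w\Omega$; that is, $w(\varphi)\geq v(b)$ for some $b\in\Omega^\times$. Since $\mathcal K$ is compact in the constructible topology, a single $b$ works for all $w\in\mathcal K$. We apply this to a basis. It follows that there is a $c'$ with $v(c')\ge v(c)$ such that $h_y$ is defined and $w(h_y-1)>0$ for all $w\in\mathcal K$ and all $y$ in
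\[B':=B(x,c')=\{y\in B\mid v(t(y))>v(c')\}.\]

Put $\DD'=\{w\in\DD\mid w(t)>v(c')\}$. We claim that for $y\in B'$,
\begin{equation}\label{hy}
\ord_s(h_y)\equiv
\begin{cases}\ord_s(t-t(y))&\text{if }s\in\DD',\\ 0&\text{otherwise}\end{cases}\pmod\ell.
\end{equation}
For $s\in\mathcal K$ this holds by the choice of $c'$. For $s\in\DD_i$ it follows from \eqref{ordformula} at $x_i$, because the orders of $h_y$ on $B(x_i,c_i)$ are divisible by $\ell$. For $s\in\DD$, formula \eqref{ordformula} gives $\ord_s(h_y)\equiv\ord_s(1-t(y)/t)$. This is zero if $s\notin\DD'$, and it is congruent to $\ord_s(t-t(y))$ in any case, by the choice of $\DD$. This proves \eqref{hy}.

The $h_y$ represent infinitely many classes modulo $\ell$-th powers, and $\ker\delta$ is finite. So by \eqref{hy} there is an $s_1\in\DD'$. By hypothesis there is an $f$ such that $\delta(f)$ has support exactly $\{s_1,s_2\}$. Let $h=\prod_{y\in B'}h_y^{\ord_y(f)}$. If $s\in\DD'$ and $y\in B\smallsetminus B'$, then $\ord_s(t-t(y))=\ord_s(1-t/t(y))=0$. Hence \eqref{ordformula} and \eqref{hy} show that $\delta(h)$ agrees with $\delta(f)$ on $\DD'$ and vanishes elsewhere. Thus $\delta(h)$ has support $\{s_1\}$, which contradicts $\lambda_{s_1}\neq0$.
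\end{proof}

\section{Hasse--Witt invariants}\label{HW}

We keep the notation $\Omega,X,E,J$ and assume in this section that $g\geq2$. Our goal is a criterion for certain characters of $\Pi:=G_E$ to be ordinary.

Let $\Phi$ be the absolute Frobenius of $X$, and let $\mathcal B=\Phi_*\OO_X/\OO_X$. Let $\theta$ be the principal polarization of $J$. Raynaud's theorem (\cite[Section~4.1]{Ray}) states that
\[\Theta=\{M\in J(\Omega)\mid H^0(X,\mathcal B\otimes M)\neq0\}\]
is the support of an effective divisor that is algebraically equivalent to $(p-1)\theta$. (Raynaud works on the Frobenius twist of $X$, which is isomorphic to $X$ as a scheme.)

\begin{lem}\label{stabilizer}
If $d\in J(\Omega)$ and $\Theta+d\subseteq\Theta$, then $(p-1)\cdot(p-1)!\cdot d=0$.
\end{lem}

\begin{proof}
Translation by $d$ permutes the irreducible components of $\Theta$. Suppose that a component $W$ has an orbit of length $m\geq p$. Effective divisors on $J$ are nef, so $(p-1)\theta-mW$ is nef. Hence $m(\theta-W)$ is ample, and so is $H:=\theta-W$. By the Riemann--Roch theorem, $H^g\geq g!$. This gives the contradiction
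\[g!=\theta^g=(H+W)^g\geq H^g+g\,H^{g-1}W>g!.\]
So all orbits have length less than $p$, and $(p-1)!\,d$ fixes every component. It therefore fixes Raynaud's divisor. Thus it lies in the kernel $J[p-1]$ of the polarization $(p-1)\theta$.
\end{proof}

Let $q=p^n$, and view $\F_q$ as a subfield of $\Omega$. By Kummer theory, every character $\chi\colon\Pi\to\F_q^\times$ has the form $\chi_f(\gamma)=\gamma(z)/z$ with $z^{q-1}=f\in E^\times$. Write
\[\dv(f)=(q-1)L+D,\]
where the coefficients of $D$ lie in $[0,q-2]$. The divisor $\dv(\chi):=D$ and the class of $L$ depend only on $\chi$. Every divisor with coefficients in $[0,q-2]$ and degree divisible by $q-1$ occurs as some $\dv(\chi)$, because $J(\Omega)$ is divisible.

Suppose that $\deg D=(q-1)e$ with $e>0$. Let $Y\to X$ be the cyclic cover defined by $\chi$. The $\chi$-eigensheaf of the direct image of $\OO_Y$ is $z\OO(L)\cong\OO(L)$, and the $q$-th power map acts on $\OO(L)$ by $h\mapsto fh^q$. By Artin--Schreier theory, the $\chi$-eigenspace of $H^1_{\text{\'et}}(Y,\F_q)$ is the set of fixed points of the induced $q$-linear map on $H^1(X,\OO(L))$. Its dimension over $\F_q$ is the \emph{Hasse--Witt invariant} of $\chi$. This is at most $h^1(\OO(L))=g-1+e$, with equality if and only if the $q$-linear map is bijective. In that case we call $\chi$ \emph{ordinary}.

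The factorization of this map according to the digits of $D$ is standard; see \cite{Bou} and \cite{Tam03}. We apply it when the only digits are $0$ and $p-1$.

\begin{prop}\label{criterion}
Let $n\geq2$, and let $S_0,\dots,S_{n-1}$ be pairwise disjoint reduced effective divisors of the same degree $e>0$. Suppose that
\begin{equation}\label{shape}
\dv(f)=(q-1)L_0+(p-1)\sum_{j=0}^{n-1}p^{\,n-1-j}S_j.
\end{equation}
Define $L_{j+1}=pL_j+(p-1)S_j$, and let $M_j\in J(\Omega)$ be the class of $L_j+S_j$. Then $\chi_f$ is ordinary if and only if none of $M_0,\dots,M_{n-1}$ lies in $\Theta$.
\end{prop}

\begin{proof}
Since $n\geq2$, the coefficients $(p-1)p^{n-1-j}$ are at most $q-2$. So $L=L_0$. Each $L_j$ has degree $-e$, and $L_n=L_0+\dv(f)$. The map $h\mapsto fh^q$ is the composition of the $p$-th power maps $\varphi_j\colon\OO(L_j)\to\OO(L_{j+1})$ with multiplication by $f$, which is an isomorphism $\OO(L_n)\to\OO(L_0)$. The spaces $H^1(X,\OO(L_j))$ all have the same dimension. Hence $\chi_f$ is ordinary if and only if every $H^1(\varphi_j)$ is injective.

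Put $M=L_j+S_j$, so that $L_{j+1}=pM-S_j$. The $p$-th power map gives a morphism of exact sequences of abelian sheaves
\[\begin{array}{ccccccccc}
0&\to&\OO(L_j)&\to&\OO(M)&\to&\OO(M)|_{S_j}&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&\OO(L_{j+1})&\to&\OO(pM)&\to&\OO(pM)|_{S_j}&\to&0.
\end{array}\]
The right vertical arrow is bijective because $S_j$ is reduced. The other two are injective, and so they have the same cokernel, namely $\mathcal B\otimes M_j$. As $H^0(X,\OO(L_{j+1}))=0$, the kernel of $H^1(\varphi_j)$ is $H^0(X,\mathcal B\otimes M_j)$.
\end{proof}

\section{Reconstruction from inertia groups}\label{reconstruction}

In this section we prove Theorem~\ref{thmB}. We first recover the principal divisors, then the pencils of divisors, and finally the field.

Let $\tilde X$ be the set of non-trivial valuations on $\bar E$ that are trivial on $\Omega$. For $\xi\in\tilde X$, the inertia group $I_\xi\subseteq\Pi$ is the stabilizer of $\xi$, and it determines $\xi$ by (V1). Let $X'/\Omega'$ be a second curve in characteristic $p$, with the corresponding notation. Fix an isomorphism $\alpha\colon\Pi\to\Pi'$ that \emph{preserves inertia}, meaning that there is a bijection $\beta\colon\tilde X\to\tilde X'$ with $\alpha(I_\xi)=I_{\beta\xi}$ for all $\xi$.

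The bijection $\beta$ is $\alpha$-equivariant. Each open subgroup $\Pi_Y\subseteq\Pi$ defines a finite separable cover $Y\to X$, and $\alpha(\Pi_Y)$ defines a cover $Y'\to X'$. We obtain bijections $\beta\colon Y(\Omega)\to Y'(\Omega')$, which we extend to divisors. They preserve ramification indices, so they commute with pull-back and push-forward. Moreover $Y$ and $Y'$ have the same genus $g_Y$, because $\Pi_Y$ has exactly $\ell^{2g_Y}$ unramified characters with values in $\Z/\ell$.

Until Theorem~\ref{geometric} we assume that $g\geq2$. We fix embeddings of $\bar\F_p$ into $\Omega$ and $\Omega'$. The next lemma is a form of Tamagawa's result that the field structure on the roots of unity is group-theoretic (\cite{Tam99}, \cite{Tam03}).

\begin{lem}\label{characters}
For each $q=p^n>2$ there is a group isomorphism $\chi\mapsto\chi'$ from $\Hom(\Pi,\F_q^\times)$ to $\Hom(\Pi',\F_q^\times)$ such that $\dv(\chi')=\beta\dv(\chi)$, and such that a ramified character $\chi$ is ordinary if and only if $\chi'$ is.
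\end{lem}

\begin{proof}
For $\xi$ over $x\in X(\Omega)$, let $\epsilon_\xi\colon I_\xi\to\F_q^\times$ be the Kummer character of a uniformizer at $x$. If $x$ has coefficient $d$ in $\dv(\chi)$, then $\chi|_{I_\xi}=\epsilon_\xi^d$. The group $I_\xi$ has a unique quotient of order $q-1$. So $\epsilon_\xi=(\epsilon_{\beta\xi}\circ\alpha)^{u_x}$ for some $u_x\in(\Z/(q-1))^\times$. Transporting a character with divisor congruent to $x-y$, and taking degrees, shows that $u_x=u_y$. Call this common value $u$.

Let $Y\to X$ be obtained by adjoining a $(q-1)$-th root $\pi$ of a uniformizer at $x$, and let $y$ be the point over $x$. Suppose that $\psi\colon\Pi_Y\to\F_p$ is ramified exactly at $y$, with Swan conductor $m$. The cover that it defines has genus $\tilde g$, where
\[2\tilde g-2=p(2g_Y-2)+(p-1)(m+1).\]
So $\alpha$ preserves $m$. Let $V$ be the group of characters $\Pi_Y\to\F_p$ that are unramified outside $y$ and have Swan conductor at most one at $y$, modulo the unramified ones. Define $V'$ in the same way using $Y'$ and $\beta y$. Then $\alpha$ induces an equivariant isomorphism $V\to V'$.

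By Artin--Schreier theory, $V$ embeds into the space $\Omega\pi^{-1}$ of polar parts at $y$. It is non-zero. Indeed, $\Phi-1$ is surjective on $H^1(Y,\OO_Y)$; so there is a function on $Y$ whose polar parts agree, up to terms of the form $b^p-b$, with $\pi^{-1}$ at $y$ and with zero elsewhere. An element $\gamma\in I_\xi$ acts on $V$ by the scalar $\epsilon_\xi(\gamma)^{-1}$. Likewise $\alpha(\gamma)$ acts on $V'$ by $\epsilon_{\beta\xi}(\alpha\gamma)^{-1}$. These two scalars thus have the same minimal polynomial over $\F_p$. Taking $\epsilon_\xi(\gamma)$ to be a generator of $\F_q^\times$, we see that $u$ is a power of $p$.

Now set $\chi'=(\chi\circ\alpha^{-1})^{1/u}$. It has the required divisor. The characters $\chi$ and $\chi\circ\alpha^{-1}$ have the same Hasse--Witt invariant, since this is defined in terms of unramified characters of the kernel. Composing with an automorphism of $\F_q$ does not change the invariant. The numbers $g$ and $e$ also agree on the two sides.
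\end{proof}

\begin{prop}\label{principal}
A divisor $C$ on $X$ is principal if and only if $\beta C$ is principal.
\end{prop}

\begin{proof}
By symmetry it suffices to prove one implication. By Bertini's theorem, every divisor class of degree at least $2g+1$ contains a reduced effective divisor that avoids any given finite set. So for each point $x$ there is a principal divisor with coefficients in $\{0,\pm1\}$ that contains $x$ and otherwise avoids a given finite set. Using these to move the points of $C$, one at a time and with multiplicity, we reduce to the case
\[C=A-B=\dv(h),\]
where $A$ and $B$ are disjoint reduced effective divisors.

Choose $n\geq3$ such that $q-1=p^n-1$ is divisible by $(p-1)^2(p-1)!$. By Lemma~\ref{characters}, we have $(\chi_h)'=\chi_{h'}$ for a function $h'$ with
\[\dv(h')=\beta A-\beta B+(q-1)N,\qquad \deg N=0.\]
Let $d_0\in J'(\Omega')$ be the class of $(p-1)N$. We will show that $\Theta'+d_0\subseteq\Theta'$. By Lemma~\ref{stabilizer}, it will follow that $(q-1)N$ is principal, and hence that $\beta A-\beta B$ is.

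Consider any function $f'$ on $X'$ with a divisor of the shape \eqref{shape}, where $S_{n-1}\geq\beta B$ and all $S_j$ are disjoint from $\beta A$. Let $M_0,\dots,M_{n-1}$ be the associated classes. The divisor of $f'h'^{\,p-1}$ has the same shape. In it, $S_{n-1}$ is replaced by $S_{n-1}+\beta A-\beta B$, and $L_0$ is replaced by $L_0+(p-1)N$. Its associated classes are $M_j+d_j$, where
\[d_j=p^jd_0\quad(j\leq n-2),\qquad d_{n-1}=p^{n-1}d_0+[\beta A-\beta B].\]
Write $\chi_{f'}=(\chi_f)'$. Then $f$ also has a divisor of the shape \eqref{shape}, formed with the divisors $\beta^{-1}S_j$. The same computation on $X$ shows that $f$ and $fh^{p-1}$ have equal associated classes, because $\dv(h)=A-B$. By Proposition~\ref{criterion}, the characters of $f$ and $fh^{p-1}$ are both ordinary or both not ordinary. By Lemma~\ref{characters}, the same holds for $f'$ and $f'h'^{\,p-1}$. Hence
\begin{equation}\label{implication}
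M_0\in\Theta'\quad\Longrightarrow\quad M_j+d_j\in\Theta'\ \text{ for some }j.
\end{equation}

Every tuple $(M_j)\in J'(\Omega')^n$ with sum zero arises from such an $f'$. To see this, choose divisor classes $s_j$ of degree $\deg B+2g+1$ with
\[s_{j+1}-s_j=M_{j+1}-pM_j\qquad(j\in\Z/n).\]
This is possible because the right hand sides add up to zero. By Bertini's theorem these classes have representatives $S_j$ of the required kind. Take $L_0$ in the class $M_0-s_0$. Inductively, $L_j$ lies in the class $M_j-s_j$. In particular $L_n-L_0$ is principal, and this divisor is the right hand side of \eqref{shape}.

Now fix $M_0\in\Theta'$. The tuples $(M_1,\dots,M_{n-1})$ with sum $-M_0$ form an irreducible variety. Since $n\geq3$, each coordinate maps this variety onto $J'$. So we can choose a tuple with $M_j+d_j\notin\Theta'$ for all $j\geq1$. By \eqref{implication}, $M_0+d_0\in\Theta'$.
\end{proof}

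Thus $\beta$ induces a group isomorphism $E^\times/\Omega^\times\to E'^\times/\Omega'^\times$. We view these groups as the projective spaces $\PP(E)$ and $\PP(E')$ over $\Omega$ and $\Omega'$.

\begin{prop}\label{lines}
The bijection $\beta\colon\PP(E)\to\PP(E')$ maps lines onto lines.
\end{prop}

\begin{proof}
Since $\beta$ is multiplicative, it suffices to treat the lines $\Lambda_f=\PP(\Omega+\Omega f)$ with $f\notin\Omega$. The line $\Lambda_{f^p}$ consists of the $p$-th powers of the points of $\Lambda_f$, and similarly on $X'$. So we may assume that $f$ is separable. A multiplicative translation replaces $f$ by $(f-c_1)/(f-c_2)$. So we may also assume that $\dv(f)=A-B$ with $A$ and $B$ disjoint, effective and reduced.

Let $\pi\colon Y\to X$ be given by $z^\ell=f$, and write $\dv(z)=A_Y-B_Y$, where $\ell A_Y=\pi^*A$ and $\ell B_Y=\pi^*B$. The space $H^0(Y,\OO(B_Y))$ is spanned by eigenvectors $z^jh$ with $h\in E$ and $0\leq j<\ell$. Such an $h$ has no poles, and it vanishes on $B$ if $j\geq2$. Hence $1,z$ is a basis. So the complete linear system $|B_Y|$ consists of the fibers of $z$. Their push-forwards to $X$ are exactly the fibers of $f$.

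By Proposition~\ref{principal} for $X$ and for $Y$, there are functions $f'$ and $z'$ with divisors $\beta A-\beta B$ and $\beta A_Y-\beta B_Y$. After scaling, $z'^{\,\ell}=f'$; and so $Y'\to X'$ is the cover given by this equation. As before, the push-forwards of the members of $|\beta B_Y|$ are the fibers of $f'$. Since $\beta$ maps $|B_Y|$ onto $|\beta B_Y|$, it maps the set of fibers of $f$ onto the set of fibers of $f'$. This says that $\beta(\Lambda_f)=\Lambda_{f'}$.
\end{proof}

We can now prove Theorem~\ref{thmB}, together with a uniqueness statement. Here the genus is arbitrary.

\begin{thm}\label{geometric}
\hspace{1em}
\begin{enumerate}[(a)]
\item If $\alpha\colon\Pi\to\Pi'$ preserves inertia, then there is an isomorphism $\sigma\colon\bar E\to\bar E'$ with $\sigma(E)=E'$ and $\sigma(\Omega)=\Omega'$ such that $\alpha(\gamma)=\sigma\gamma\sigma^{-1}$ for all $\gamma\in\Pi$.
\item Every automorphism of $\bar E$ that commutes with $\Pi$ is a power of Frobenius.
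\end{enumerate}
\end{thm}

\begin{proof}
We begin with a remark. Let $\varphi_1,\varphi_2$ be two field embeddings that take non-constant functions to non-constant functions, and suppose that $\varphi_1(f)/\varphi_2(f)$ is constant for all $f\ne0$. Comparing $f$ and $f+1$ shows that this constant is $1$ for non-constant $f$. Hence $\varphi_1=\varphi_2$.

(a) Let $Y\to X$ be a Galois cover of genus at least two. We apply Proposition~\ref{lines} to $Y$. By the fundamental theorem of projective geometry (\cite[Chapter~III]{Baer}), $\beta$ is induced by a bijection $\sigma_Y\colon\Omega(Y)\to\Omega'(Y')$ that is semilinear with respect to an isomorphism $\Omega\to\Omega'$. Scale it so that $\sigma_Y(1)=1$. For $f\neq0$, the semilinear maps $h\mapsto\sigma_Y(fh)$ and $h\mapsto\sigma_Y(f)\sigma_Y(h)$ induce the same map of projective spaces and agree at $1$. So they are equal. Thus $\sigma_Y$ is a field isomorphism with $\dv(\sigma_Yf)=\beta\dv(f)$ for all $f\neq 0$.

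By the remark, this property determines $\sigma_Y$, and the maps $\sigma_Y$ are compatible as $Y$ varies. The map $\alpha(\gamma)\sigma_Y\gamma^{-1}$ has the same property, so it equals $\sigma_Y$. In the limit we get an $\alpha$-equivariant isomorphism of separable closures, which maps $E$ onto $E'$. It extends uniquely to $\bar E$.

(b) Such an automorphism $\tau$ preserves $E^{\pf}$. It therefore preserves $\Omega$, which is the set of elements of $E^{\pf}$ that are $\ell^m$-th powers for all $m$. It fixes every $\xi\in\tilde X$, since it fixes $I_\xi$. The value group of $\ord_x$ on $E^{\pf}$ is $\Z[1/p]$, and so $\ord_x\circ\,\tau=p^{a_x}\ord_x$ for some $a_x\in\Z$. Since $\dv(\tau f)$ has degree zero, $x\mapsto p^{a_x}$ induces a homomorphism $\Pic(X)\to\Z[1/p]$. It vanishes on the divisible group $J(\Omega)$, so $a_x$ does not depend on $x$. After composing with a power of Frobenius, we may assume that $a_x=0$. Then for every $f\in\bar E^\times$, the function $\tau(f)/f$ has value zero at each $\xi$, and so it is constant. By the remark, $\tau$ is the identity.
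\end{proof}

\section{The birational anabelian conjecture}\label{conjecture}

We now return to function fields $F/k$ and $F'/k'$ as in the Introduction. What remains is to show that the arithmetic Galois group determines the inertia groups inside the geometric one.

Replacing $F/k$ by $Fk^{\pf}/k^{\pf}$ changes neither the Galois groups nor the perfect closures. So in the proofs of Proposition~\ref{inertia} and Theorem~\ref{main} we assume that $k$ and $k'$ are perfect. We put $\Omega=\bar k$, $E=F\Omega=\Omega(X)$ and $\Pi=\Pi_F$, and similarly for $F'$. Decomposition and inertia groups are now taken in $G_F$ and $G_{F'}$. For $\xi\in\tilde X$ we have $I_\xi=D_\xi\cap\Pi$, and $D_\xi$ has open image in $G_k$.

\begin{prop}\label{inertia}
Suppose that $G_k$ is not a pro-$p$ group. Let $\alpha\colon G_F\to G_{F'}$ be an isomorphism with $\alpha(\Pi)=\Pi'$. Then $\alpha|_\Pi$ preserves inertia.
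\end{prop}

\begin{proof}
Choose $\ell\neq p$ such that $G_k$ contains a copy of $\Z_\ell$. Let $\xi\in\tilde X$, let $Z\cong\Z_\ell$ be a Sylow $\ell$-subgroup of $I_\xi$, and let $N$ be the normalizer of $Z$ in $D_\xi$. By the Frattini argument, $N$ has open image in $G_k$. So $N$ contains a subgroup $A=Z\rtimes\Z_\ell$. By (V3), there is a valuation $w$ on $\bar F'$ with $\alpha(A)\subseteq D_w$ and $\alpha(A)\cap I_w\neq1$.

We claim that $w|_{E'}$ is value-transcendental. It is not immediate over $\Omega'$, since $D_w\cap\Pi'$ contains $\alpha(Z)$ and so is not a pro-$p$ group. Suppose that it is residue-transcendental. Let $S$ be a Sylow $\ell$-subgroup of $D_w$ containing $\alpha(A)$. Then $S\cap I_w$ is a non-trivial abelian normal subgroup of $S$. Moreover $S\cap\Pi'$ maps onto a Sylow $\ell$-subgroup of the absolute Galois group of a function field, so it is not procyclic. By (V3), the group $\alpha^{-1}(S)$ lies in the decomposition group of a non-trivial valuation. Since it contains $Z$, it lies in $D_\xi$ by (V1). Thus $\alpha^{-1}(S\cap\Pi')\subseteq I_\xi$. But all pro-$\ell$ subgroups of $I_\xi$ are procyclic. This proves the claim.

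Hence $w$ is henselian, with algebraically closed residue field, on the fixed field $K$ of $\alpha(Z)$. We replace $w$ by the extension of $c_K$. By (V2), we then have $\alpha(Z)\subseteq I_w$ and $\alpha(N)\subseteq D_w$. The first inclusion shows that $w|_{E'}$ is still value-transcendental. The second shows that the decomposition group of $w|_{\Omega'}$ is open in $G_{k'}$.

Carry out this construction for one $\xi$ over each $x\in X(\Omega)$. We obtain groups $Z_x$ and valuations $w_x$ on $E'$. The restriction map
\[\Hom(\Pi,\Z/\ell)\to\bigoplus_x\Hom(Z_x,\Z/\ell)\]
is the divisor map modulo $\ell$, up to a non-zero scalar in each coordinate. We transport it by $\alpha$ to $\Hom(\Pi',\Z/\ell)\cong E'^\times/E'^{\times\ell}$. Its $x$-coordinate is non-zero. It vanishes on $f$ if $\ell$ divides $\ord_{w_x}(f)$, because $E'(f^{1/\ell})$ is then unramified at $w_x$. So it is a non-zero multiple of $\ord_{w_x}$ modulo $\ell$. If every $w_x$ is trivial on $\Omega'$, then each is a point of $X'$. If not, then Lemma~\ref{comparable} and Proposition~\ref{points} apply. In both cases, each $w_x$ refines a point. Since the choices were arbitrary, we conclude that for all $\xi$ and $Z$ there is a $\xi'\in\tilde X'$ with $\alpha(Z)\subseteq I_{\xi'}$.

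Let $U$ be an open normal subgroup of $I_\xi$, and let $N_U$ be the normalizer of $Z\cap U$ in $I_\xi$. The Frattini argument gives $I_\xi=UN_U$. For $\gamma\in N_U$, the non-trivial group $\alpha(Z\cap U)$ fixes both $\xi'$ and $\alpha(\gamma)\xi'$. By (V1), these valuations are equal. Hence $\alpha(N_U)\subseteq I_{\xi'}$. The union of the $N_U$ is dense in $I_\xi$, so $\alpha(I_\xi)\subseteq I_{\xi'}$. Applying the same result to $\alpha^{-1}$, and using (V1) once more, we see that equality holds and that $\xi\mapsto\xi'$ is bijective.
\end{proof}

Part (a) of the next result is Theorem~\ref{thmA}, and part (b) shows that its hypothesis is necessary.

\begin{thm}\label{main}
Let $F$ and $F'$ be function fields of one variable of characteristic $p>0$, with fields of constants $k$ and $k'$.
\begin{enumerate}[(a)]
\item Suppose that $G_k$ is not a pro-$p$ group. Then every isomorphism $\alpha\colon G_F\to G_{F'}$ with $\alpha(\Pi_F)=\Pi_{F'}$ has the form $\gamma\mapsto\sigma\gamma\sigma^{-1}$, for an isomorphism $\sigma\colon\bar F\to\bar F'$ with $\sigma(F^{\pf})=F'^{\pf}$ and $\sigma(k^{\pf})=k'^{\pf}$. The isomorphism $\sigma$ is unique up to a power of Frobenius.
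\item Suppose that $G_k$ is a pro-$p$ group. Then $G_F$ has an automorphism over $G_k$ that is not of this form.
\end{enumerate}
\end{thm}

\begin{proof}
(a) By Proposition~\ref{inertia} and Theorem~\ref{geometric}(a), there is a $\sigma$ with $\sigma(E)=E'$ and $\sigma(\Omega)=\Omega'$ that induces $\alpha$ on $\Pi$. For $\gamma\in G_F$, the automorphism $\sigma^{-1}\alpha(\gamma)^{-1}\sigma\gamma$ commutes with $\Pi$. So it is a power of Frobenius, by Theorem~\ref{geometric}(b). It maps $E$ onto $E$, so it is the identity. Thus $\sigma$ induces $\alpha$ on $G_F$. Taking fixed fields in $\bar F$ and in $\Omega$ gives the assertions about perfect closures. Uniqueness follows from Theorem~\ref{geometric}(b).

(b) In this case $G_F$ is a free profinite group of infinite rank (\cite[Section~9.4]{Jar}). Let $(b_i)$ be a basis converging to $1$, and let $c_j$ be the $\ell$-component of $b_j$ in the procyclic group that $b_j$ generates. Then $c_j\in\Pi$. For $i\neq j$, replacing $b_i$ by $b_ic_j$ therefore defines an automorphism of $G_F$ over $G_k$. These automorphisms act on $H:=\Hom(G_F,\Z/\ell)\cong\bigoplus_i\F_\ell$ as the elementary transvections. So the group that they generate is transitive on $H\smallsetminus\{0\}$.

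An automorphism of the form in (a) preserves the number of points of $X$ at which an element of $H$ ramifies. So it suffices to show that this number is not constant on $H\smallsetminus\{0\}$. The infinite group $H$ embeds into $\Hom(\Pi,\Z/\ell)$, and thus only finitely many of its elements are unramified. Given $\chi\ne0$ in $H$, the elements that are unramified at all branch points of $\chi$ form a subgroup of finite index. Choose a ramified element $\psi$ of this subgroup. Then $\chi+\psi$ has more branch points than $\chi$.
\end{proof}

Suppose that $k=k'$ and that $\alpha$ induces the identity on $G_k$. Then $\sigma|_{\bar k}$ commutes with $G_k$. Over a local field this forces $\sigma$ to be $k$-linear up to Frobenius, and we obtain the conjecture in Grothendieck's formulation.

\begin{cor}\label{local}
Let $F$ and $F'$ be function fields of one variable with field of constants $k=\F_q((s))$. Then the natural map
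\[\Isom_{k^{\pf}}(F^{\pf},F'^{\pf})\to\Isom_{G_k}(G_F,G_{F'})/\Inn(\Pi_{F'})\]
is bijective.
\end{cor}

\begin{proof}
By Theorem~\ref{main}(a), it suffices to show that an automorphism $\tau$ of $\bar k$ that commutes with $G_k$ is a power of Frobenius. By (V1), $\tau$ preserves the valuation ring. It acts on the value group $\Z[1/p]$ of $k^{\pf}$ by a power of $p$. After composing with a power of Frobenius, we may assume that it preserves the valuation.

Let $k_1=\F_{q_1}((s_1))$ be any finite separable extension of $k$, and let $K=k_1^{\pf}\bar\F_p$. Then $\tau(K)=K$, and $\tau$ acts trivially on $\Hom(G_K,\F_p)=K/\{b^p-b\}$. For $a\in K$, let $a_m\in\bar\F_p$ be the coefficient of $s_1^{-m}$. For $m>0$ in $\Z[1/p]$, the finite sum $\sum_{j\in\Z}(a_{mp^j})^{p^{-j}}$ is additive in $a$ and vanishes on the elements $b^p-b$. Hence
\[\sum_j\bigl(\tau(c)\,\tau(a)_{mp^j}\bigr)^{p^{-j}}=\sum_j\bigl(c\,a_{mp^j}\bigr)^{p^{-j}}\qquad\text{for all }c\in\bar\F_p.\]
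Take $a=1/s_1$ and $m=1$. Then $\tau(a)_1\neq0$, and the right hand side is $c$. By linear independence of characters, $\tau$ is the identity on $\bar\F_p$. A second application of linear independence gives $\tau(a)_m=a_m$ for all $a$ and all $m>0$. So $\tau(a)-a$ is integral for every $a\in K$. For fixed $b\in K$, the valuation of
\[a\,(\tau(b)-b)=(\tau(ab)-ab)-(\tau(a)-a)\,\tau(b)\]
is therefore bounded below as $a$ varies. Thus $\tau(b)=b$. Since $k_1$ was arbitrary, $\tau$ is the identity.
\end{proof}

\begin{rem}
The condition $\alpha(\Pi_F)=\Pi_{F'}$ is not automatic. For example, it fails for the automorphism that interchanges the variables of $F=\F_p(s,t)$, with $k=\F_p(s)$. We do not know whether the abstract group $G_F$ determines $F^{\pf}$ for every $k$ as in Theorem~\ref{main}(a).
\end{rem}

\end{document}
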